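\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{recall}[thm]{Reminder}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\Zlbar}{\overline{\Z}_\ell}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Frob}{Frob}
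\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The wild part of the local Langlands parametrization]{Hecke operators in the pro-$p$ Iwahori subgroup and the wild part of the local Langlands parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $k$ be a finite field with $q$ elements, of characteristic $p$. Put $K=k((t))$, and write $W_K$ for its Weil group and $P\subset W_K$ for the wild inertia subgroup. Let $G$ be a split connected reductive group over $k$, with a split maximal torus $T$ and opposite Borel subgroups $B=TN$ and $B^-$. Let $\rho$ be the half sum of the positive roots and $\wh G$ the dual group. No assumption is made on $p$ or $q$.

Let $U\subset G(k[[t]])$ be the inverse image of $N(k)$. It is a pro-$p$ Iwahori subgroup, and we normalize the Haar measure of $G(K)$ by $\vol(U)=1$. Representations of $G(K)$ and of $U$ are smooth and complex. We fix a prime $\ell\ne p$ and an isomorphism $\Qlbar\simeq\C$.

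Genestier and Lafforgue \cite{GL} attach to every irreducible representation $\pi$ of $G(K)$ a semisimple parameter $\sigma_\pi:W_K\to\wh G(\C)$. Let $f$ be a regular function on $\wh G^m$ invariant under simultaneous conjugation, and let $w=(w_1,\dots,w_m)\in W_K^m$. Their construction gives an element $\mf z_{f,w}$ of the Bernstein center which acts on $\pi$ by the scalar
\[
f(\sigma_\pi(w)):=f(\sigma_\pi(w_1),\dots,\sigma_\pi(w_m)).
\]
Knowing these elements is the same as knowing the map $\pi\mapsto\sigma_\pi$. They are defined through nearby cycles on stacks of shtukas, and Remark 1.6 of \cite{GL} points out the lack of an explicit formula for them. We give such a formula when the $w_i$ lie in $P$. An element $\mf z$ of the Bernstein center is regarded as the invariant distribution $\mf z(\xi)=(\mf z*\xi)(1)$, which determines it.

The formula involves the following objects. Let $F=k(t)$, so that $K$ is the completion of $F$ at $0$. Let $\A'$ be the ring of ad\`eles of $F$ outside $\{0,\infty\}$ and $\mc O'\subset\A'$ the integral ad\`eles. Let
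\[
\mc H=C_c\big(G(\mc O')\backslash G(\A')/G(\mc O'),\Z\big)
\]
be the unramified Hecke ring of the curve $\Gm$. Let $I\subset G(k[[t^{-1}]])$ be the inverse image of $B^-(k)$. For $n$ in the normalizer $\mc N$ of $T$, let $\sgn(n)$ be the sign of its image in the finite Weyl group. Define $\chi:G(F_\infty)\to\{0,\pm1\}$ by
\[
\chi(ni)=\sgn(n)\quad(n\in\mc N(F_\infty),\ i\in I),\qquad \chi=0\ \text{ outside }\mc N(F_\infty)I .
\]
For $h\in\mc H$ put
\begin{equation}\label{theta}
\theta(h)=\sum_{\gamma\in G(F)\cap U}\chi(\gamma)\,h(\gamma^{-1})\,[\gamma]\ \in\ \Z[U].
\end{equation}
We shall see that this sum is finite.

By a \emph{parameter of Steinberg type} we mean a continuous semisimple homomorphism $\sigma:W_F\to\wh G(\Qlbar)$ with two properties. It is unramified on $\Gm$. The semisimplification of its restriction at $\infty$ is the parameter of the Steinberg representation, that is, it is unramified and sends Frobenius to a conjugate of $\rho(q):=(2\rho)(q^{1/2})$. Through the Satake isomorphism, such a $\sigma$ defines a character $h\mapsto h(\sigma)$ of $\mc H$.

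\begin{thm}\label{main}
\begin{itemize}
\item[a)] The map $\theta:\mc H\to\Z[U]$ is a ring homomorphism.
\end{itemize}
To each irreducible representation $\tau$ of $U$ one can attach parameters of Steinberg type $\sigma_{\tau,i}$, for $1\le i\le\dim\tau$, with the following two properties.
\begin{itemize}
\item[b)] For every $h\in\mc H$,
\[
\det\big(X-\tau(\theta(h))\big)=\prod_{i=1}^{\dim\tau}\big(X-h(\sigma_{\tau,i})\big).
\]
\item[c)] For every $f$ as above and every $w\in P^m$, the invariant distribution $\mf z_{f,w}$ is supported on the union of the conjugates of $U$. For $\xi\in C^\infty(U)$ it is given by the finite sum
\begin{equation}\label{formula}
\mf z_{f,w}(\xi)=\sum_{\tau}\tr\tau(\xi)\ \sum_{i=1}^{\dim\tau}f\big(\sigma_{\tau,i}(w)\big).
\end{equation}
\end{itemize}
\end{thm}

Let $V$ be a representation of $\wh G$. By b), the Frobenius traces of the semisimple local system $\bigoplus_iV\circ\sigma_{\tau,i}$ on $\Gm$ are the finite character sums $\tr\tau(\theta(h))$, for suitable $h\in\mc H\otimes\C$. They determine this local system by Chebotarev's theorem. By c), the wild monodromy of these local systems at $0$ determines $V\circ\sigma_\pi|_P$ for \emph{every} irreducible representation $\pi$ of $G(K)$. Thus $V\circ\sigma_\pi|_P$ is characterized by the elementary formula \eqref{theta}.

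\begin{rem}
For $G=\Gm$, let $x$ be the closed point defined by an irreducible polynomial $Q$ with $Q(0)=1$. Then $\theta$ sends the usual Hecke operator at $x$ to $Q^{-1}\in1+tk[[t]]$, and the theorem is the classical description of the wild part of local class field theory.

For $G=GL_2$ and $a\in k^\times$, let $h$ be the characteristic function of the double coset of $\mathrm{diag}((t-a)^{-1},1)$ at the place $a$. Then
\[
\theta(h)=\sum_{b\in k}\begin{bmatrix}1-t/a&b\\0&1\end{bmatrix}
+\sum_{c\in k}\begin{bmatrix}1&0\\ct&1-t/a\end{bmatrix}
-\sum_{bc=1/a}\begin{bmatrix}1&b\\ct&1\end{bmatrix}.
\]
If $\tau$ is an affine generic character of $U$, the first two sums vanish in $\tau$ and the third is a Kloosterman sum.
\end{rem}

A \emph{wild parameter} is a $\wh G(\C)$-conjugacy class $\psi$ of homomorphisms $P\to\wh G(\C)$ with open kernel. Let $\Irr_\psi$ be the set of irreducible $\pi$ such that $\sigma_\pi|_P\in\psi$. Let $\mu$ be the Plancherel measure of $G(K)$.

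\begin{cor}\label{count}
For every irreducible representation $\tau$ of $U$ and every wild parameter $\psi$,
\[
\int_{\Irr_\psi}\dim\Hom_U(\tau,\pi)\,d\mu(\pi)=\#\{\,i:\ \sigma_{\tau,i}|_P\in\psi\,\}.
\]
The wild parameters of the irreducible representations of $G(K)$ that contain $\tau$ are exactly the classes of the $\sigma_{\tau,i}|_P$. In particular there are at most $\dim\tau$ of them.
\end{cor}

Because $\theta$ has integer coefficients and $U$ is a pro-$p$ group, the $p$-adic slopes of these local systems can be determined at every point.

\begin{thm}\label{slopes}
Let $\sigma$ be one of the $\sigma_{\tau,i}$. Let $x$ be a closed point of $\Gm$, with residue field of cardinality $q_x$, and let $v$ be a valuation of $\overline\Q$ with $v(q_x)=1$. Then $\sigma(\Frob_x)$ is conjugate to an element $s\in\wh T(\overline\Q)$ such that
\[
v(\lambda(s))=\langle\rho,\lambda\rangle\qquad\text{for all }\lambda\in X^*(\wh T)=X_*(T).
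\]
In particular $\sigma(\Frob_x)$ is regular semisimple for every $x$.
\end{thm}

For $GL_n$ this gives a statement about sheaves alone.

\begin{cor}\label{GLn}
Let $\mc E$ be an irreducible lisse $\Qlbar$-sheaf of rank $n$ on $\Gm$ over $k$, with determinant of finite order. Suppose that inertia at $\infty$ acts unipotently with a single Jordan block. Then, whatever the ramification of $\mc E$ at $0$, its slopes at every closed point of $\Gm$ are $\frac{1-n}2,\frac{3-n}2,\dots,\frac{n-1}2$.
\end{cor}

Cotner and Feng \cite{CF} compute the parameter on the whole inertia group for Yu's supercuspidal representations. These exhaust the supercuspidal representations when $p$ does not divide the order of the Weyl group. For $GL_n$, Bushnell and Henniart relate $\sigma_\pi|_P$ to the endo-class of $\pi$ (see \cite{BH}). Over $p$-adic fields, Scholze \cite{Sch13} characterizes the correspondence for $GL_n$ by distributions built from nearby cycles. Theorem~\ref{main} covers all representations of all split groups in all positive characteristics, including the exceptional groups at bad primes. It uses no construction or classification of supercuspidal representations.

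When $\tau$ is an affine generic character, one recovers the situation studied by Gross \cite{Gr11} and by Heinloth, Ng\^o and Yun \cite{HNY}, which Yun extended to epipelagic representations \cite{Yun}. In those works the automorphic data are rigid. In the present generality they are not, and an exact multiplicity formula takes the place of rigidity. For Kloosterman sheaves, Theorem~\ref{slopes} is due to Dwork and Sperber \cite{Sp} for $GL_n$, and to Xu and Zhu \cite{XZ} for other groups. Gan, Harris and Sawin \cite{GHS} used Poincar\'e series on the projective line to study the ramification of $\sigma_\pi$. The idea of controlling wild inertia by congruences modulo all primes other than $p$ comes from \cite{DHKM} and \cite{DL}.

\begin{rem}
The theorem falls short of a description of the whole local correspondence. It does not compute $\sigma_\pi$ outside $P$, it does not describe the fibers of $\pi\mapsto\sigma_\pi$, and only split groups are treated. Its proof uses the existence theorems of \cite{VL} and \cite{GL}. Also, for general $\wh G$ the representations $V\circ\sigma$ need not determine the conjugacy class of $\sigma$. The conjugacy classes of the $\sigma_{\tau,i}$ in c) are then supplied by \cite{VL}.
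\end{rem}

The proof has two ingredients. The first is that the automorphic forms which are unramified on $\Gm$ and of Steinberg type at $\infty$ form a representation of $G(K)$ whose restriction to $U$ is the regular representation. This is an affine analogue of the freeness of the Steinberg module of a finite reductive group over a Sylow $p$-subgroup. For $GL_2$, freeness statements of this kind go back to Serre \cite[II.2.9]{Se} and Teitelbaum \cite{Te}. The second is that the trace of an idempotent with coefficients in $\overline\Z[1/p]$ depends only on its restriction to the topologically unipotent elements. For this we adapt to $G(K)$ the cyclic permutation arguments of Zalesskii \cite{Za}, Bass \cite{Ba} and Cliff \cite{Cl} for discrete groups.

\section{Idempotents of the Bernstein center and reduction to two propositions}

We begin by stating the known results on the two parametrizations that will be used.

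\begin{recall}\label{known}
\begin{itemize}
\item[(i)] The map $\pi\mapsto\sigma_\pi$ is compatible with normalized parabolic induction, with twisting by characters that factor through a homomorphism $G\to\Gm$, and with pullback to a central extension of $G$ by a split torus. For split tori it is given by class field theory \cite[Th.~0.1 and Rem.~0.2]{GL}.
\item[(ii)] Let $M$ be a split reductive group and $\Pi$ a cuspidal automorphic representation of $M$ over $F$, with central character of finite order. There is a continuous semisimple $\sigma:W_F\to\wh M(\Qlbar)$, unramified wherever $\Pi$ is, whose restriction at each place $x$ has semisimplification $\sigma_{\Pi_x}$ \cite[Th.~0.1]{VL}, \cite[Th.~0.1]{GL}.
\item[(iii)] If $f$ is defined over $\Zlbar$, convolution by $\mf z_{f,w}$ preserves the space of $\Zlbar$-valued functions in $C_c^\infty(G(K))$ \cite[Th.~1.1 and Rem.~1.2]{GL}.
\item[(iv)] The complex parameter $\sigma_\pi$ depends neither on $\ell$ nor on the isomorphism $\Qlbar\simeq\C$, when the square root of $q$ is taken to be the positive one. Indeed $\sigma_\pi$ is the Fargues--Scholze parameter by \cite{LH}, and the latter has this property by \cite[Th.~1.1]{Sch25}.
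\end{itemize}
\end{recall}

Put $R=\overline\Z[1/p]\subset\C$, and let $H(R)$ be the set of $R$-valued functions in $C_c^\infty(G(K))$. Compact open subsets of $G(K)$ have volume in $\Z[1/p]$, so $H(R)$ is stable under convolution. Let $G(K)^0$ be the open normal subgroup generated by the parahoric subgroups. The quotient $G(K)/G(K)^0$ is abelian. Let
\[
\mc U=\bigcup_{g\in G(K)}gUg^{-1}\ \subset\ G(K)^0 .
\]
This set is open and closed, by Lemma~\ref{elements} below.

By (i), the class of $\sigma_\pi|_P$ is constant on each Bernstein component. So each wild parameter $\psi$ defines an idempotent $e_\psi$ of the Bernstein center, which acts by $1$ on $\Irr_\psi$ and by $0$ on the other irreducible representations. Given a compact open subgroup $J$, only finitely many components contain a representation with nonzero $J$-fixed vectors. Hence for $w\in P^m$ we have
\begin{equation}\label{expand}
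\mf z_{f,w}=\sum_\psi f(\psi(w))\,e_\psi ,
\end{equation}
and the sum is finite on each test function.

\begin{lem}\label{integral}
Convolution by $e_\psi$ preserves $H(R)$. For each coset of $G(K)^0$, it preserves the space of functions supported in that coset.
\end{lem}

\begin{proof}
Let $\xi\in H(R)$, and let $\Psi$ be a finite set of wild parameters containing $\psi$ and all $\psi'$ with $e_{\psi'}*\xi\ne0$. The members of $\Psi$ factor through a common finite quotient $Q$ of $P$, which is a $p$-group. Let $w\in P^m$ list representatives of all the elements of $Q$.

Take any prime $\ell\ne p$ and any isomorphism $\Qlbar\simeq\C$. By (iv), this choice does not affect $e_\psi$. Each $\psi'\in\Psi$ has a representative with values in $\wh G(\Zlbar)$, so $\psi'(w)$ is a $\Zlbar$-point of the quotient $\wh G^m/\!/\wh G$.

These points have distinct reductions. Indeed, $\ell$ does not divide $|Q|$. So homomorphisms $Q\to\wh G(\overline{\mathbb F}_\ell)$ have closed orbits, and two homomorphisms $Q\to\wh G(\Zlbar)$ with conjugate reductions are conjugate (see \cite[Appendix A]{DHKM}).

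Consequently there is an invariant function $f$ over $\Zlbar$ which equals $1$ at $\psi(w)$ and $0$ at $\psi'(w)$ for the other $\psi'\in\Psi$. Then $e_\psi*\xi=\mf z_{f,w}*\xi$, and this function takes values in $\Zlbar$ by (iii). A complex number which lies in $\Zlbar$ for all $\ell\ne p$ and all isomorphisms $\Qlbar\simeq\C$ belongs to $R$. This proves the first assertion.

Let $\omega$ be a character of $G(K)/G(K)^0$. Choose a central extension $G_1$ of $G$ by a split torus such that $G_1$ has simply connected derived group. The pullback of $\omega$ to $G_1(K)$ is a product of unramified characters that factor through homomorphisms $G_1\to\Gm$. The group $\wh G_1$ is generated by its center and its subgroup $\wh G$. So (i) shows that $\Irr_\psi$ is stable under twisting by $\omega$. This means that $e_\psi*(\omega\xi)=\omega\cdot(e_\psi*\xi)$ for all $\xi$. Since $\omega$ is arbitrary, the second assertion follows.
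\end{proof}

Theorem~\ref{main} will follow from the next two propositions. The first is global and is proved in Section~\ref{sec-St}. The second is local and is proved in Section~\ref{sec-cyc}.

\begin{prop}\label{prop-M}
There is an admissible representation $\mc M$ of $G(K)$, with a commuting action of $\mc H$, which has the following properties.
\begin{itemize}
\item[a)] There is an isomorphism $\mc M\simeq C^\infty(U)$ under which $U$ acts by right translation and $h\in\mc H$ acts by the finite sum
\[
(h\phi)(u)=\sum_{\gamma\in G(F)\cap U}\chi(\gamma)\,h(\gamma^{-1})\,\phi(\gamma u).
\]
\item[b)] The character $\Theta$ of $\mc M$ satisfies $\Theta(H(R))\subset R$. Moreover $\Theta(\xi)=\xi(1)$ whenever $\xi$ is supported in $\mc U$.
\item[c)] Let $J\subset U$ be an open subgroup. Consider an irreducible subquotient of $\mc M^J$ under $\mc H$ and the Hecke algebra of $(G(K),J)$. Write it as $\pi^J$, with $\pi$ irreducible and $\mc H$ acting by a character $\lambda$. Then there is a parameter of Steinberg type $\sigma$ such that $\lambda(h)=h(\sigma)$ for all $h$, and such that $\sigma|_P$ is conjugate to $\sigma_\pi|_P$.
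\end{itemize}
\end{prop}

\begin{prop}\label{prop-supp}
\begin{itemize}
\item[a)] Let $D$ be an invariant distribution on $G(K)$ with $D(H(R))\subset R$. Let $\varepsilon\in H(R)$ be an idempotent supported in $G(K)^0$. Then $D(\varepsilon)=D(\varepsilon\one_{\mc U})$.
\item[b)] For every wild parameter $\psi$, the distribution $e_\psi$ is supported in $\mc U$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}, granting the two propositions]
The group ring $\Z[U]$ acts faithfully on $C^\infty(U)$ on the right, by $(\phi\cdot\gamma)(u)=\phi(\gamma u)$. By Proposition~\ref{prop-M} a), $h$ acts as $\theta(h)$. Since $\mc H$ is commutative, $\theta$ is a ring homomorphism. This is a).

Fix $\tau$, and an open normal subgroup $J\subset U$ on which $\tau$ is trivial. Taking matrix coefficients identifies the dual space of $\tau$ with
\[
\Hom_U(\tau,\mc M)=\Hom_U(\tau,\mc M^J),
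\]
and $h$ acts on this space by the transpose of $\tau(\theta(h))$. Let $(\pi_j^J,\lambda_j)$ be the composition factors of $\mc M^J$, and let $\sigma_j$ be the parameters given by Proposition~\ref{prop-M} c). We define the family $(\sigma_{\tau,i})_i$ by repeating each $\sigma_j$ exactly $\dim\Hom_U(\tau,\pi_j)$ times. The functor $\Hom_U(\tau,-)$ is exact, so this family has $\dim\tau$ members and satisfies b).

Let $\xi_\tau$ be the complex conjugate of the character of $\tau$, extended by zero to $G(K)$. Then $(\dim\tau)\xi_\tau$ is an idempotent of $H(R)$. By Lemma~\ref{integral},
\[
\varepsilon=(\dim\tau)\,e_\psi*\xi_\tau
\]
is an idempotent of $H(R)$ supported in $G(K)^0$. Computing its trace on the composition factors of $\mc M^J$ gives
\[
\Theta(\varepsilon)=\dim\tau\cdot\#\{i:\sigma_{\tau,i}|_P\in\psi\}.
\]
On the other hand, Proposition~\ref{prop-supp} a) and Proposition~\ref{prop-M} b) give
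\[
\Theta(\varepsilon)=\Theta(\varepsilon\one_{\mc U})=\varepsilon(1).
\]
Therefore
\begin{equation}\label{key}
e_\psi(\xi_\tau)=\#\{i:\sigma_{\tau,i}|_P\in\psi\}.
\end{equation}

For $\xi\in C^\infty(U)$, the average of $\xi$ under conjugation by $U$ is $\sum_\tau\tr\tau(\xi)\,\xi_\tau$. Since $e_\psi$ is invariant, \eqref{key} and \eqref{expand} give \eqref{formula}. The assertion about the support follows from \eqref{expand} and Proposition~\ref{prop-supp} b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
We have $\tr\pi(\xi_\tau)=\dim\Hom_U(\tau,\pi)$. By the Plancherel formula \cite{Wa}, the integral in the corollary equals $e_\psi(\xi_\tau)$, so the first assertion is \eqref{key}.

Some member of $\Irr_\psi$ contains $\tau$ if and only if the idempotent $\varepsilon$ above is nonzero. If the integral vanishes, then $\pi(\varepsilon)=0$ for $\mu$-almost all $\pi$, and so $\varepsilon=0$ by the Plancherel formula. The converse is clear. This gives the second assertion.
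\end{proof}

\section{Automorphic forms of Steinberg type at infinity}\label{sec-St}

Let
\[
\Gamma=\{\gamma\in G(k[t]):\gamma(0)\in N(k)\}=G(F)\cap\big(U\times G(\mc O')\big).
\]
This is a discrete subgroup of $G(F_\infty)$. An element of $\Gamma\cap I$ is constant and lies in $N(k)\cap B^-(k)$, so $\Gamma\cap I=\{1\}$.

Let $\widetilde W=\mc N(F_\infty)/T(k[[t^{-1}]])$ be the extended affine Weyl group. The Iwahori subgroup $I$ defines a length function $l$ on $\widetilde W$, a set $S$ of simple reflections, and the subgroup $\Omega$ of elements of length zero. In this section $w$ denotes an element of $\widetilde W$. We choose a representative $\dot w\in\mc N(k[t,t^{-1}])$ for each $w$. For $s\in S$ put $I_s=I\cup I\dot sI$.

For an affine root $a=\alpha+n$, let $U_a=\{x_\alpha(ct^n):c\in k\}$, where $x_\alpha$ parametrizes the root group of $\alpha$. Call $a$ positive if $n>0$, or if $n=0$ and $\alpha>0$. Then $U_a\subset\Gamma$ for $a>0$, and $U_a\subset I$ for $a<0$.

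We shall use the Birkhoff decomposition (see \cite{Fa} and \cite[Prop.~1.1]{HNY})
\begin{equation}\label{birkhoff}
G(F_\infty)=\bigsqcup_{w\in\widetilde W}\Gamma\dot wI .
\end{equation}

\begin{defi}
A function $\eta$ on $G(F_\infty)/I$ is \emph{harmonic} if, for all $g\in G(F_\infty)$,
\[
\sum_{y\in I_s/I}\eta(gy)=0\quad(s\in S),\qquad \eta(g\dot\omega)=\sgn(\dot\omega)\,\eta(g)\quad(\omega\in\Omega).
\]
\end{defi}

Equivalently, the characteristic function of $I\dot wI$ acts on $\eta$ by $\sgn(\dot w)$ for every $w$, where $I$ is given volume $1$. This is the character by which the Iwahori--Hecke algebra acts on the line of $I$-fixed vectors of the Steinberg representation $\mathrm{St}$. A nonzero harmonic function therefore generates a copy of $\mathrm{St}$ under right translation \cite{Bo}.

\begin{lem}\label{harmonic}
The function $\chi$ is harmonic, and its restriction to $\Gamma$ is the characteristic function of $\{1\}$. Its restriction to each coset $\Gamma g$ has finite support. A harmonic function which vanishes on $\Gamma$ is zero.
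\end{lem}

\begin{proof}
The support of $\chi$ is the union of the cosets $\dot wI$. A coset $gI_s$ either misses this support, or meets it in exactly two cosets $\dot wI$ and $\dot w\dot sI$, on which $\chi$ takes opposite values. The condition on $\Omega$ holds because $\dot\omega$ normalizes $I$. So $\chi$ is harmonic.

By \eqref{birkhoff}, a coset $\Gamma g$ meets only one of the sets $\dot wI$. The intersection is finite because $\Gamma$ is discrete and $I$ is compact. For $g=1$ it is $\Gamma\cap I=\{1\}$.

Let $\eta$ be harmonic and zero on $\Gamma$. We show by induction on $l(w)$ that $\eta$ vanishes on $\Gamma\dot wI$. The case $l(w)=0$ follows from the condition on $\Omega$. Otherwise write $w=w's$ with $s\in S$ and $l(w')=l(w)-1$. Let $a$ be the positive simple affine root attached to $s$. Then $I_s=U_aI\sqcup\dot sI$, so
\[
\dot w'I_s=U_{w'a}\,\dot w'I\ \sqcup\ \dot wI .
\]
The affine root $w'a$ is positive, because $l(w's)>l(w')$. Hence $U_{w'a}\subset\Gamma$, and for $\gamma\in\Gamma$ harmonicity gives
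\[
\eta(\gamma\dot w)=-\sum_{y\in U_{w'a}}\eta(\gamma y\dot w')=0 . \qedhere
\]
\end{proof}

Write $\A=K\times F_\infty\times\A'$ for the ad\`eles of $F$, and $g=(g_0,g_\infty,g')$ for an element of $G(\A)$.

\begin{defi}
Let $\mc M$ be the space of complex functions on $G(F)\backslash G(\A)$ which are right invariant under $G(\mc O')$, under $I$ and under some open subgroup of $G(K)$, and which are harmonic in the variable $g_\infty$.
\end{defi}

No condition of support or of cuspidality is imposed. The group $G(K)$ acts on $\mc M$ by right translation, and $\mc H$ acts by $(h\varphi)(g)=\int_{G(\A')}h(y)\varphi(gy)\,dy$, with $\vol G(\mc O')=1$.

\begin{proof}[Proof of Proposition~\ref{prop-M}]
a) First we have
\begin{equation}\label{classnumber}
G(K)\times G(\A')=G(F)\cdot\big(U\times G(\mc O')\big).
\end{equation}
Indeed $k[t]$ is a principal ideal domain, so $B(K\times\A')=B(F)\,B(k[[t]]\times\mc O')$. The Iwasawa decomposition then gives \eqref{classnumber} with $G(k[[t]])$ in place of $U$. Finally $G(k[[t]])=G(k)U$.

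Consider the map $\mc M\to C^\infty(U)$ that sends $\varphi$ to $u\mapsto\varphi(u,1,1)$. Suppose that $\varphi$ lies in its kernel. For $u\in U$ and $\gamma\in\Gamma$ we have $\varphi(u,\gamma,1)=\varphi(\gamma^{-1}u,1,1)=0$. By Lemma~\ref{harmonic}, $\varphi$ vanishes on $U\times G(F_\infty)\times\{1\}$. So $\varphi=0$ by \eqref{classnumber}.

Conversely, let $\phi\in C^\infty(U)$, extended by zero to $G(K)$. Put
\begin{equation}\label{poincare}
\varphi(g)=\sum_{\gamma\in G(F)}\phi(\gamma g_0)\,\chi(\gamma g_\infty)\,\one_{G(\mc O')}(\gamma g').
\end{equation}
For fixed $g$, the elements $\gamma$ with $\gamma g_0\in U$ and $\gamma g'\in G(\mc O')$ form one coset $\Gamma\gamma_0$. So the sum is finite, by Lemma~\ref{harmonic}. The same lemma shows that $\varphi\in\mc M$ and that $\varphi(u,1,1)=\phi(u)$. Thus the restriction map is an isomorphism. It clearly commutes with right translation by $U$.

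Applying $h$ to \eqref{poincare} replaces the last factor by
\[
\int h(y)\,\one_{G(\mc O')}(\gamma g'y)\,dy=h\big((\gamma g')^{-1}\big).
\]
Evaluating at $(u,1,1)$ gives the formula in a). The elements $\gamma\in G(F)\cap U$ with $h(\gamma^{-1})\ne0$ form finitely many cosets $\Gamma\gamma_0$. Hence that sum, and the sum \eqref{theta}, are finite. The representation $\mc M$ is admissible because $\dim\mc M^J=[U:J]$ for every open subgroup $J\subset U$.

b) The $R$-valued functions in $\mc M$ form a $G(K)$-stable $R$-module. By \eqref{poincare} it corresponds to $C^\infty(U,R)$. Let $\xi\in H(R)$ be bi-invariant under an open subgroup $J\subset U$. Then $\xi$ preserves the free $R$-module of $R$-valued functions on $U/J$, so $\Theta(\xi)\in R$.

If $\xi$ is supported in $U$, then $\Theta(\xi)$ is its trace on the regular representation of $U$, which is $\xi(1)$. By invariance the same holds if $\xi$ is supported in a conjugate of $U$. These conjugates are compact and open, so every test function supported in $\mc U$ is a finite sum of such functions.

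c) A nonzero element of $\mc M$ generates, under $G(F_\infty)$, the admissible representation $\mathrm{St}$. It is therefore an automorphic form \cite[5.7 and 5.8]{BJ}.

The space $\mc M^J$ is a module over the Hecke algebra of $G(\A)$ at level $J\times I\times G(\mc O')$. Hence the given subquotient is the space of fixed vectors, at this level, of an irreducible subquotient $\Pi$ of the space of automorphic forms. We have $\Pi_0=\pi$ and $\Pi_\infty=\mathrm{St}$. Moreover $\Pi$ is unramified on $\Gm$, with Hecke character $\lambda$.

By \cite[Prop.~2]{La}, $\Pi$ is a constituent of the representation parabolically induced from a cuspidal representation $\Pi'$ of a Levi subgroup $M$. By the Iwasawa decomposition, $\Pi'$ is unramified on $\Gm$. It is the twist of a cuspidal representation $\Pi''$, with central character of finite order, by the unramified character attached to an element $z$ of the connected center of $\wh M$.

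Let $\sigma''$ be a parameter of $\Pi''$ as in Reminder~\ref{known} (ii), and put
\[
\sigma=\sigma''\cdot z^{\deg}:W_F\to\wh M(\Qlbar)\subset\wh G(\Qlbar).
\]
This parameter is semisimple and unramified on $\Gm$. By Reminder~\ref{known} (i) and (ii), its restriction at every place $x$ has semisimplification $\sigma_{\Pi_x}$. So $\sigma$ is of Steinberg type and $\lambda(h)=h(\sigma)$. Finally, $\sigma(P)$ is finite, so semisimplifying $\sigma|_{W_K}$ does not change the conjugacy class of $\sigma|_P$. This class is therefore that of $\sigma_\pi|_P$.
\end{proof}

\section{Cyclic permutations and the support of idempotents}\label{sec-cyc}

The purpose of this section is to prove Proposition~\ref{prop-supp}. Here $\ell$ denotes a variable prime different from $p$. We shall use that $\bigcap_n\ell^nR=0$.

Fix a closed embedding $G\subset SL_d$, and speak of the eigenvalues of $g\in G(K)$ by means of this embedding. Call $g$ \emph{bounded} if all its eigenvalues have absolute value $1$. Equivalently, $g$ lies in a compact open subgroup. For bounded $g$, let $o(g)$ be the least common multiple of the orders of the reductions of the eigenvalues in $\overline k^\times$. It divides $q^{d!}-1$. The valuations of the eigenvalues, and the integer $o(g)$, are locally constant and invariant under conjugation.

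\begin{lem}\label{elements}
\begin{itemize}
\item[a)] The set $\mc U$ consists of the bounded $g\in G(K)^0$ with $o(g)=1$.
\item[b)] For each $\ell$ there is an integer $b\geq1$ such that no bounded $g$ with $\ell\mid o(g)$ is an $\ell^b$-th power in $G(K)$.
\item[c)] Let $g$ be unbounded. For each $\ell$ there is an integer $b\ge1$, depending only on $\ell$ and the valuations of the eigenvalues of $g$, such that $g$ is not an $\ell^b$-th power.
\item[d)] An unbounded $g$ has a neighborhood $Y$ such that every compact set is disjoint from the product set $Y^n$ for all large $n$.
\end{itemize}
\end{lem}

\begin{proof}
a) An element $g$ is bounded with $o(g)=1$ if and only if $g-1$ is topologically nilpotent. Since $g^{p^n}-1=(g-1)^{p^n}$, this means that $g^{p^n}\to1$. The elements of $\mc U$ have this property. Conversely, a bounded element of $G(K)^0$ lies in a parahoric subgroup. If $g^{p^n}\to1$, then $g$ lies in a pro-$p$ Sylow subgroup of that parahoric subgroup, and this is a conjugate of $U$.

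b) If $g=y^{\ell^b}$, then $y$ is bounded and $\ell^{b+1}$ divides $o(y)$. This is impossible for large $b$, because $o(y)$ divides $q^{d!}-1$.

c) The valuations of eigenvalues of elements of $G(K)$ lie in $\frac1{d!}\Z$, and one of those of $g$ is nonzero.

d) The largest absolute value of an eigenvalue of $g$ is greater than $1$, since $\det g=1$. Write $K^d=V_1\oplus V_2$, where $V_1$ corresponds to the eigenvalues of largest absolute value and $V_2$ to the others. Operator norms can be made arbitrarily close to spectral radii. So we can choose $c>1$ and an ultrametric norm, for which this sum is orthogonal, such that
\[
\|gv\|\ge c\|v\|\ \text{ on }V_1,\qquad \|g|_{V_2}\|<c .
\]
Let $Y=\{y\in G(K):\|y-g\|<c\}$. Each $y\in Y$ preserves the cone $\{v_1+v_2:\|v_1\|\ge\|v_2\|\}$ and satisfies $\|yv\|\ge c\|v\|$ on it. So the elements of $Y^n$ have norm at least $c^n$.
\end{proof}

\begin{lem}\label{cyclic}
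Let $C=\Z/\ell^n\Z$ act continuously on a profinite set $X$, with all stabilizers of order at most $\ell^b$, where $b\le n$. Let $\nu$ be a finitely additive, $C$-invariant, $R$-valued function on the compact open subsets of $X$. Then $\nu(X)\in\ell^{n-b}R$.
\end{lem}

\begin{proof}
A point $x$ with stabilizer $C_x$ has a compact open neighborhood $Y$ which is stable under $C_x$ and disjoint from $cY$ for all $c\notin C_x$. For every $C$-stable compact open set $Z\subset CY$ we have
\[
\nu(Z)=[C:C_x]\,\nu(Z\cap Y)\in\ell^{n-b}R .
\]
By compactness, $X$ is a finite disjoint union of such sets $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-supp} a)]
Partition the unbounded elements according to the valuations of their eigenvalues, and the bounded elements according to $o(g)$. The parts are open, closed and invariant, and only finitely many of them meet $\supp\varepsilon$. By Lemma~\ref{elements} a), it suffices to show that $D(\varepsilon\one_E)=0$ for each part $E$ other than $\{o=1\}$. By Lemma~\ref{elements} b) and c), there are $\ell\ne p$ and $b$ such that $E$ contains no $\ell^b$-th power.

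Let $n\ge b$ and $L=\ell^n$. Consider the compact open set
\[
X=\{(g_1,\dots,g_L)\in(\supp\varepsilon)^L:\ g_1\cdots g_L\in E\}.
\]
The group $C=\Z/L\Z$ acts on $X$ by cyclic permutation, because $E$ is invariant under conjugation. If a point has a stabilizer of order $\ell^c$, then $g_1\cdots g_L$ is an $\ell^c$-th power. So $c<b$.

For a compact open set $Y\subset X$, let $\xi_Y$ be the direct image of $\one_Y\cdot\varepsilon^{\otimes L}$ under the product map $G(K)^L\to G(K)$, and put $\nu(Y)=D(\xi_Y)$. The set $Y$ is a finite disjoint union of products $Y_1\times\dots\times Y_L$ of compact open sets. For such a product,
\[
\xi_Y=(\varepsilon\one_{Y_1})*\dots*(\varepsilon\one_{Y_L})\in H(R).
\]
So $\nu$ takes values in $R$. It is $C$-invariant because $D(\xi*\xi')=D(\xi'*\xi)$.

Since $\varepsilon$ is idempotent, $\xi_X=\varepsilon\one_E$. Lemma~\ref{cyclic} now gives $D(\varepsilon\one_E)\in\ell^{n-b}R$ for all $n\ge b$. Hence $D(\varepsilon\one_E)=0$.
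\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-supp} b)]
Write $e=e_\psi$. By Lemma~\ref{integral}, the distribution $e$ is supported in $G(K)^0$. It remains to show that $e$ vanishes on the bounded elements with $o(g)>1$, and on the unbounded elements.

For $g\in G(K)$ and $L\ge2$, give the fiber
\[
Z_{g,L}=\{(g_1,\dots,g_L):g_1\cdots g_L=g\}
\]
the measure $dg_1\cdots dg_{L-1}$. As $G(K)$ is unimodular, omitting any other coordinate gives the same measure. Compact open subsets of $Z_{g,L}$ have measure in $\Z[1/p]$. The integral of $\xi^{\otimes L}$ over $Z_{g,L}$ is $\xi^{*L}(g)$.

\smallskip
\emph{Bounded elements.} Let $J_0$ be a compact open subgroup and $J$ an open normal pro-$p$ subgroup of $J_0$. Put $\varepsilon=\vol(J)^{-1}e*\one_J$. This is an idempotent of $H(R)$, invariant under conjugation by $J_0$. We have $e(\one_{g^{-1}J})=\vol(J)\,\varepsilon(g)$, and $J$ may be taken arbitrarily small. So it suffices to show that $\varepsilon(g)=0$ for $g\in J_0$ with $o(g)>1$.

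Let $\ell$ be a prime dividing $o(g)$, and let $b$ be as in Lemma~\ref{elements} b). Let $n\ge b$ and $L=\ell^n$. The closure $A$ of the group generated by $g$ acts by simultaneous conjugation on
\[
\widetilde X=Z_{g,L}\cap(\supp\varepsilon)^L .
\]
This action commutes with the homeomorphism
\[
r(g_1,\dots,g_L)=(g_2,\dots,g_L,\ g^{-1}g_1g)
\]
of $\widetilde X$. The map $r$ preserves both the measure and the function $\varepsilon^{\otimes L}$, and $r^L$ is conjugation by $g^{-1}$. So $r$ induces an action of $\Z/L\Z$ on the profinite set $X=\widetilde X/A$. Integrating $\varepsilon^{\otimes L}$ over inverse images defines an invariant $R$-valued $\nu$ on $X$, with $\nu(X)=\varepsilon(g)$.

Suppose that the class of $(g_1,\dots,g_L)$ has a stabilizer of order $L'=\ell^c>1$, and put $j=L/L'$. Then there is $a\in A$ such that $g_{i+j}=a^{-1}g_ia$ for $1\le i\le L-j$. With $y=g_1\cdots g_j$ we obtain
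\[
g=y\,(a^{-1}ya)\cdots(a^{1-L'}ya^{L'-1})=(ya^{-1})^{L'}a^{L'} .
\]
So $ga^{-L'}$ is an $\ell^c$-th power. The element $a$ is a limit of powers of $g$, and $o$ is locally constant. Hence $o(ga^{-L'})=o(g^{1-mL'})$ for some integer $m$. This number is divisible by $\ell$, because $1-mL'$ is prime to $\ell$. Thus $c<b$.

Lemma~\ref{cyclic} gives $\varepsilon(g)\in\ell^{n-b}R$ for all $n\ge b$. So $\varepsilon(g)=0$.

\smallskip
\emph{Unbounded elements.} Let $Y$ be a compact open set such that $Y^n$ eventually avoids every compact set. By Lemma~\ref{elements} d), it suffices to show that $e(\one_Y)=0$ for all such $Y$. Choose an open pro-$p$ subgroup $J$ under which $Y$ is bi-invariant. Put
\[
\varepsilon=\vol(J)^{-1}e*\one_J,\qquad \xi=e*\one_Y\in H(R).
\]
Then $\xi^{*\ell}=\varepsilon*\one_Y^{*\ell}$, and $\varepsilon$ has compact support. So $\xi^{*\ell}(1)=0$ for all large primes $\ell$.

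For large $\ell$ the group $G(K)$ has no element of order $\ell$, since $\ell$ would have to divide $q^{d!}-1$. Cyclic permutation therefore acts freely on $Z_{1,\ell}$ outside the point $(1,\dots,1)$. The integral of $\xi^{\otimes\ell}$ over $Z_{1,\ell}\cap(J\times\dots\times J)$ is $\xi(1)^\ell\vol(J)^{\ell-1}$. By Lemma~\ref{cyclic}, the integral over the rest of the support lies in $\ell R$.

Hence $\xi(1)^\ell\in\ell R$ for all large $\ell$. A nonzero algebraic number is a unit at almost all primes, so $e(\one_Y)=\xi(1)=0$.
\end{proof}

This completes the proof of Theorem~\ref{main} and Corollary~\ref{count}.

\begin{rem}
The first half of the last proof is the analogue for $G(K)$ of Osima's theorem \cite{Os}, that the $\ell$-block idempotents of a finite group are supported on $\ell$-regular elements. That central idempotents of reductive $p$-adic groups are supported on compact elements is a theorem of Dat \cite{Da}. We gave a direct argument for the case needed here.
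\end{rem}

\section{Slopes}

\begin{lem}\label{trivial}
Let $\sigma$ be the parameter attached to the trivial representation of $U$. Then $\sigma(\Frob_x)$ has semisimple part conjugate to $\rho(q_x)$, for every closed point $x$ of $\Gm$.
\end{lem}

\begin{proof}
An irreducible representation with a nonzero $U$-fixed vector is a subquotient of a tamely ramified principal series. So its parameter is trivial on $P$, by Reminder~\ref{known} (i). By Corollary~\ref{count}, $\sigma$ is tame at $0$. At $\infty$, inertia acts through unipotent elements, because $\sigma$ is of Steinberg type.

The tame geometric fundamental group of $\Gm$ is generated by inertia at $\infty$. Its image under $\sigma$ is therefore unipotent. This image is normalized by the Zariski closure of $\sigma(W_F)$, which is reductive, so it is trivial. Thus $\sigma$ factors through the degree map, and the lemma follows from the condition at $\infty$.
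\end{proof}

\begin{proof}[Proof of Theorem~\ref{slopes}]
For a dominant $\lambda\in X_*(T)$, let $V_\lambda$ be the irreducible representation of $\wh G$ with highest weight $\lambda$. Let $h_\lambda$ be the spherical function at $x$ with Satake transform $q_x^{\langle\rho,\lambda\rangle}\tr V_\lambda$. It has integer values \cite[\S3]{Gr98}, so $h_\lambda\in\mc H$.

Let $w_0$ be the longest element of the Weyl group. By Lemma~\ref{trivial}, the augmentation of $\theta(h_\lambda)$ is
\[
c_\lambda=\sum_{\kappa}\dim V_\lambda(\kappa)\ q_x^{\langle\rho,\kappa-w_0\lambda\rangle}\equiv1\pmod p ,
\]
where $\kappa$ runs over the weights of $V_\lambda$.

The representation $\tau$ factors through a finite $p$-group $U/J$, and the augmentation ideal of $\mathbb F_p[U/J]$ is nilpotent. So some power of $\theta(h_\lambda)-c_\lambda$ has image in $p\,\Z[U/J]$. By Theorem~\ref{main} b), $h_\lambda(\sigma)$ is therefore an algebraic integer congruent to $1$ modulo every prime above $p$.

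Let $s\in\wh T$ be conjugate to the semisimple part of $\sigma(\Frob_x)$. All the numbers $\tr(s\,|\,V_\lambda)$ are algebraic, so $s\in\wh T(\overline\Q)$. We have just shown that
\begin{equation}\label{unit}
v\big(\tr(s\,|\,V_\lambda)\big)=-\langle\rho,\lambda\rangle\qquad\text{for all dominant }\lambda .
\end{equation}

For $n\ge1$, the number $\tr(s^n\,|\,V_\lambda)$ is an integral combination of the $\tr(s\,|\,V_\kappa)$ with $\kappa\le n\lambda$. Its valuation is therefore at least $-n\langle\rho,\lambda\rangle$. So the series $\sum_n\tr(s^n\,|\,V_\lambda)X^n$ converges for $v(X)>\langle\rho,\lambda\rangle$. It is a rational function with a pole at the inverse of each eigenvalue of $s$ on $V_\lambda$. Hence these eigenvalues have valuation at least $-\langle\rho,\lambda\rangle$. By \eqref{unit}, this bound is attained.

Define $\nu\in X^*(T)\otimes\Q$ by $v(\lambda(s))=\langle\nu,\lambda\rangle$. After conjugating $s$ by the Weyl group, we may assume that $\nu$ is dominant. The least valuation of an eigenvalue of $s$ on $V_\lambda$ is then $\langle\nu,w_0\lambda\rangle$. So
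\[
\langle\nu,w_0\lambda\rangle=-\langle\rho,\lambda\rangle=\langle\rho,w_0\lambda\rangle
\]
for all dominant $\lambda$, and therefore $\nu=\rho$.

In particular no root of $\wh G$ takes the value $1$ on $s$. The connected centralizer of $s$ is thus $\wh T$, and the unipotent part of $\sigma(\Frob_x)$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{GLn}]
By \cite[Th.~VI.9 and Cor.~VII.5]{LL}, $\mc E$ corresponds to a cuspidal representation $\Pi$ of $GL_n$ over $F$. It is unramified on $\Gm$, its central character has finite order, and $\Pi_\infty$ is an unramified twist of $\mathrm{St}$. After twisting by $z^{\deg}$ for a root of unity $z$, which does not change the slopes, we may assume that $\Pi_\infty=\mathrm{St}$.

Then $\Pi$ contains a nonzero eigenvector for $\mc H$ which belongs to $\mc M$. Its eigencharacter occurs in $\Hom_U(\tau,\mc M)$ for some $\tau$. So it is the character of one of the $\sigma_{\tau,i}$, and Theorem~\ref{slopes} applies.
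\end{proof}

\section{The case of wild parameters with finite centralizer}

Suppose that $G$ is semisimple. Let $\psi$ be a wild parameter with finite centralizer in $\wh G$, and assume that $\Irr_\psi$ is not empty. By Reminder~\ref{known} (i), the members of $\Irr_\psi$ are supercuspidal. We write $d(\pi)$ for their formal degrees. The next statement extends to all these parameters the existence of Kloosterman sheaves proved in \cite{HNY}.

\begin{prop}
There is a cuspidal representation $\Pi$ of $G$ over $F$ which is unramified on $\Gm$ and satisfies $\Pi_0\in\Irr_\psi$ and $\Pi_\infty=\mathrm{St}$. Its parameter is a $\wh G$-local system on $\Gm$ with wild monodromy $\psi$ at $0$, with regular unipotent monodromy at $\infty$, and with slopes $\rho$ at every closed point. For every irreducible representation $\tau$ of $U$,
\[
\#\{i:\sigma_{\tau,i}|_P\in\psi\}=\sum_{\pi\in\Irr_\psi}d(\pi)\dim\Hom_U(\tau,\pi).
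\]
\end{prop}

\begin{proof}
The displayed formula is Corollary~\ref{count}, since $\mu(\{\pi\})=d(\pi)$ for supercuspidal $\pi$. It shows that some $\sigma=\sigma_{\tau,i}$ satisfies $\sigma|_P\in\psi$.

The finite group $\sigma(P)$ has finite centralizer, so it lies in no proper parabolic subgroup of $\wh G$. In the proof of Proposition~\ref{prop-M} c) we must therefore have $M=G$, and the representation $\Pi$ found there is cuspidal. The assertion about the slopes is Theorem~\ref{slopes}.

The image of $\sigma$ lies in no proper parabolic subgroup. Hence the Weil--Deligne representation of $\mathrm{Ad}\circ\sigma$ at $\infty$ is pure of weight zero. This consequence of the theorems of L.~Lafforgue and Deligne is \cite[Lemma 11.4]{ST}. Frobenius at $\infty$ has semisimple part $\rho(q)$. So all the weights are even, and the part of weight zero has dimension $\dim\wh T$. By purity, the kernel of the monodromy operator also has dimension $\dim\wh T$. The monodromy at $\infty$ is therefore regular unipotent.
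\end{proof}

\begin{rem}
The formal degree conjecture \cite{HII} expresses $d(\pi)$ in terms of the adjoint $\gamma$-factor of $\sigma_\pi$. Through the proposition, it predicts the exact value of the count on the left. We do not prove this prediction.
\end{rem}

\begin{thebibliography}{DHKM}

\bibitem[Ba]{Ba} H.~Bass, \emph{Euler characteristics and characters of discrete groups}, Invent. Math. 35 (1976).

\bibitem[Bo]{Bo} A.~Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. 35 (1976).

\bibitem[BJ]{BJ} A.~Borel and H.~Jacquet, \emph{Automorphic forms and automorphic representations}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[BH]{BH} C.~Bushnell and G.~Henniart, \emph{Higher ramification and the local Langlands correspondence}, Ann. of Math. 185 (2017).

\bibitem[Cl]{Cl} G.~Cliff, \emph{Zero divisors and idempotents in group rings}, Canad. J. Math. 32 (1980).

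\bibitem[CF]{CF} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[Da]{Da} J.-F.~Dat, \emph{Quelques propri\'et\'es des idempotents centraux des groupes $p$-adiques}, J. reine angew. Math. 554 (2003).

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

\bibitem[DL]{DL} J.-F.~Dat and T.~Lanard, \emph{Depth zero representations over $\overline\Z[1/p]$}, arXiv:2202.03982.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).

\bibitem[GHS]{GHS} W.~T.~Gan, M.~Harris and W.~Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R.~Beuzart-Plessis, arXiv:2109.07737.

\bibitem[GL]{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

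\bibitem[Gr98]{Gr98} B.~Gross, \emph{On the Satake isomorphism}, in: Galois representations in arithmetic algebraic geometry, London Math. Soc. Lecture Note Ser. 254 (1998).

\bibitem[Gr11]{Gr11} B.~Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. 133 (2011).

\bibitem[HNY]{HNY} J.~Heinloth, B.~C.~Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).

\bibitem[HII]{HII} K.~Hiraga, A.~Ichino and T.~Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008).

\bibitem[LL]{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[VL]{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[La]{La} R.~Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

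\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Os]{Os} M.~Osima, \emph{Note on blocks of group characters}, Math. J. Okayama Univ. 4 (1955).

\bibitem[ST]{ST} W.~Sawin and N.~Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Sch13]{Sch13} P.~Scholze, \emph{The local Langlands correspondence for $GL_n$ over $p$-adic fields}, Invent. Math. 192 (2013).

\bibitem[Sch25]{Sch25} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Sp]{Sp} S.~Sperber, \emph{Congruence properties of the hyper-Kloosterman sum}, Compositio Math. 40 (1980).

\bibitem[Te]{Te} J.~Teitelbaum, \emph{The Poisson kernel for Drinfeld modular curves}, J. Amer. Math. Soc. 4 (1991).

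\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[XZ]{XZ} D.~Xu and X.~Zhu, \emph{Bessel $F$-isocrystals for reductive groups}, Invent. Math. 227 (2022).

\bibitem[Yun]{Yun} Z.~Yun, \emph{Epipelagic representations and rigid local systems}, Selecta Math. 22 (2016).

\end{thebibliography}

\end{document}
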